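\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Dense Branching and the Lorenz System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In real time, every solution of the Lorenz system approaches a compact set of zero volume. We prove that in complex time the solutions are not confined at all. Apart from the equilibria and the solutions on the $z$-axis, every solution has an analytic continuation whose graph is dense in $\C\times\C^3$. More generally, any $n$ such solutions that are distinct up to the symmetry of the system have a joint graph that is dense in $\C\times\C^{3n}$. This holds at Lorenz's parameter values and at all parameter values outside nine explicit planes. The continuation is also ergodic, distinct solutions are algebraically independent, and no nontrivial solution can be obtained from linear equations and equations of order at most two. Viswanath and \c{S}ahuto\u{g}lu asked what constraints the location $t_0$ and the constants $C$, $D$ of a psi series singularity of a real solution must satisfy. We show that the triples $(t_0,C,D)$ of any one nontrivial solution are dense in $\C^3$.

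\medskip
\noindent{\bf AMS:} 34M35, 34M15, 37F75, 37D45.
\end{abstract}

\section{Introduction}

The Lorenz system
\begin{align}
\frac{dx}{dt}&=\sigma(y-x)\nonumber\\
\frac{dy}{dt}&=rx-y-xz\nonumber\\
\frac{dz}{dt}&=-bz+xy
\label{lorenz}
\end{align}
at the classical values $\sigma=10$, $r=28$, $b=8/3$ is the standard example of a simple law with complicated solutions \cite{Lorenz}. Its solutions are analytic functions of $t$, and one would like to know what kind of functions they are. Where are their singularities? What values do their branches take? Are different solutions related, and can any of them be expressed by simpler functions?

Viswanath and \c{S}ahuto\u{g}lu \cite{VS} proposed an analytic theory of \eqref{lorenz} and supplied its local part, a family of convergent expansions at logarithmic singularities known as psi series. This paper is about the global part. We show that the logarithms in those expansions force the solutions to branch as widely as possible.

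The parameters may be any complex numbers with
\begin{equation}
\sigma\, b\, r\,(2\sigma-b)(3\sigma+b-1)(6\sigma-b-2)(\sigma+1-b)(b-1)(3\sigma-b-1)\neq0.
\label{params}
\end{equation}
This condition is assumed throughout, and the classical values satisfy it. Some condition is needed. For instance, if $b=2\sigma$, then $(x^2-2\sigma z)e^{2\sigma t}$ is constant on every solution.

\subsection{Dense solutions of the Lorenz system}

By a solution we mean a holomorphic solution $u=(x,y,z)$ near some point of the $t$-plane. Its {\it mirror image} $(-x,-y,z)$ is again a solution.

\begin{defn}
A solution is {\it trivial} if it is an equilibrium or lies on the $z$-axis. An $n$-tuple $u_1,\ldots,u_n$ of solutions near a common point is {\it admissible} if no $u_j$ is trivial and, for $i\ne j$, $u_i$ is neither $u_j$ nor its mirror image. The {\it complete graph} of the tuple is the set of all points $(t,u_1(t),\ldots,u_n(t))$ obtained by continuing the $n$ solutions analytically along one and the same path.
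\end{defn}

Our main theorem is proved in Section 4.

\begin{thm}
The complete graph of every admissible $n$-tuple is dense in $\C\times\C^{3n}$. In particular, the complete graph of every nontrivial solution is dense in $\C\times\C^3$.
\label{main}
\end{thm}

Admissibility is plainly necessary. The solutions need not be generic in any sense, so the theorem applies to each periodic orbit on the Lorenz attractor. Continued around a suitable closed loop in the $t$-plane, such an orbit comes back as close as we please to any given point of $\C^3$. A single loop will send any admissible collection of solutions close to independently chosen targets.

\subsection{Singularities and solvability: three consequences}

At the classical parameters, the psi series of \cite{VS} begin
\[
x=\frac{2i}{t-t_0}+\frac{71i}{9}-\frac{9880i}{81}(\eta+C)(t-t_0)+\cdots,
\]
where $\eta$ is $\log(t-t_0)$ up to an additive constant. A second free constant $D$ enters as the term $iD(t-t_0)^3$. Question 1.3 of \cite{VS} asks what constraints $t_0$, $C$ and $D$ must satisfy if the series is an analytic continuation of a real solution. Its authors suspected that $D$ is real.

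\begin{thm}
At the classical parameters, let $u$ be any nontrivial solution, real or not. The triples $(t_0,C,D)$ of the psi series that are analytic continuations of $u$ are dense in $\C^3$.
\label{data}
\end{thm}

Thus there is no constraint that defines a proper closed set. In Section 5 we show that $D$ can fail to be real even at a singularity directly above or below the real axis. Theorem \ref{data} also bears on Question 1.2 of \cite{VS}, about continuation to the whole plane except for branch points: the branch points lie over a dense subset of the plane.

The second consequence excludes first integrals, even those that depend on time and are merely measurable.

\begin{thm}
If a Lebesgue measurable subset of $\C\times\C^3$ is a union of complete graphs, then either it or its complement has measure zero.
\label{ergodic}
\end{thm}

The third gives a precise sense in which the Lorenz system cannot be solved. Let $\mathcal M$ be the field of meromorphic functions on $\C$. A {\it differential field} will mean a field of meromorphic functions on a disc that contains $\C$ and is closed under differentiation. Solutions are taken on the same disc.

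\begin{thm}
\begin{enumerate}
\item[(i)] The $3n$ components of an admissible $n$-tuple are algebraically independent over $\mathcal M$.
\item[(ii)] If $u$ is a nontrivial solution and $K$ is any differential field, the transcendence degree of $K(u)$ over $K$ is $0$ or $3$.
\item[(iii)] Let $\mathcal M=K_0\subset K_1\subset\cdots\subset K_m$ be differential fields. Suppose that each $K_i$ either has transcendence degree at most $2$ over $K_{i-1}$, or is generated over $K_{i-1}$ by a fundamental matrix of a linear differential system with coefficients in $K_{i-1}$. Then no nontrivial solution is algebraic over $K_m$.
\end{enumerate}
\label{algebra}
\end{thm}

The towers in (iii) allow quadratures, linear equations of any order, elliptic functions and the Painlev\'e transcendents, in any finite succession.

The idea of the proof of Theorem \ref{main} is as follows. After $N$ turns around a psi series singularity, a solution resembles an elliptic function with periods of size $\abs N^{-1/2}$, so there are further singularities close by. Passing to one of them changes the constants of the psi series by a large amount. However, if we take the commutator of this passage with a single turn, and then do so once more, the change is nearly a translation of $D$ of size $\abs N^{-1/2}$. Repeating it produces every translation of $D$ in the limit. The single commutator then moves $C$, and the passage itself moves $t_0$. All this happens in an arbitrarily small disc of the $t$-plane, which is why one solution can be moved without disturbing the others.

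\section{A brief history of work on branching and integrability}

Tabor and Weiss \cite{TW} found the psi series of the Lorenz system. Their convergence was treated by Melkonian and Zypchen \cite{MZ} and by Viswanath and \c{S}ahuto\u{g}lu \cite{VS}. Levine and Tabor \cite{LT} resummed the leading logarithms to explain the recursive clustering of singularities seen in computations, as they did with Fournier \cite{FLT} for the Duffing equation. The observation that a solution looks elliptic after many turns comes from that work. Averaging over the elliptic limit of \eqref{lorenz} is familiar from the study of real orbits at large $r$ \cite{Robbins}.

Kruskal proposed dense branching as the mark of a nonintegrable equation \cite{KC}, and R.~D. Costin and Kruskal \cite{CK} proved it for a class of first order equations. For the Lorenz system, the rigorous results on nonintegrability known to us exclude invariants of particular kinds. Llibre and Zhang \cite{LZ} and Swinnerton-Dyer \cite{SD} classified the invariant algebraic surfaces, and Huang, Shi and Li \cite{HSL} studied meromorphic and formal first integrals. Theorem \ref{main} excludes every proper closed subset of $\C^3$ that is invariant in complex time, except for sets of trivial solutions.

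Density and ergodicity of the leaves of generic polynomial foliations of $\C^2$ go back to Khudai-Verenov and Ilyashenko; see \cite{IY}. Loray and Rebelo \cite{LR} constructed open sets of foliations with these properties in all dimensions. Those results do not apply to a prescribed system such as \eqref{lorenz}, which has a whole line of singular points at infinity \cite[Example 11]{FS}. From that subject we borrow the idea of recovering flows as limits of iterates of maps close to the identity, and of producing such maps by commutators \cite{Ghys,Nakai,LR}.

Statement (ii) of Theorem \ref{algebra} is the property that model theorists call strong minimality. Independence theorems like (i) are known for the first Painlev\'e equation \cite{Nishioka}, among others. Jaoui \cite{Jaoui} proved strong minimality for polynomial vector fields of degree at least two with algebraically independent coefficients, a class that does not contain \eqref{lorenz}. The principle that independence of solutions implies strong minimality is known in model theory; see Freitag, Jaoui and Moosa \cite{FJM}. Section 5 gives a direct version of that deduction.

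\section{Psi series with a small parameter}

The substitution
\[
q=\frac{x}{2i},\qquad q'=\frac{\sigma(y-x)}{2i},\qquad w=\sigma(r-1-z)+\frac{x^2}{2}
\]
is a polynomial automorphism of $\C^3$. It turns \eqref{lorenz} into the case $\ep=1$ of
\begin{equation}
q''+\ep a q'=2q^3+wq,\qquad w'=\ep(kq^2-bw)+\ep^3c,
\label{sys}
\end{equation}
where $a=\sigma+1$, $k=4\sigma-2b$ and $c=b\sigma(r-1)$. The mirror image is now given by $q\mapsto-q$. If $(q,w)$ is a solution for $\ep=1$, then for any $\ep\neq0$ the functions $\ep q(s+\ep\tau)$ and $\ep^2w(s+\ep\tau)$ of $\tau$ solve \eqref{sys}. We call this {\it rescaling about $s$}. The energy $H=q'^2-q^4-wq^2$ satisfies
\begin{equation}
H'=\ep(-2aq'^2-kq^4+bwq^2)-\ep^3cq^2.
\label{energy}
\end{equation}

Three constants will recur:
\[
\kappa=\frac{k(3b+k-a)}{3},\qquad \ell=\frac{3b+2k-2a}{3},\qquad \theta=\frac{(a-b)\ell}{2\kappa}.
\]
In terms of the original parameters, $\kappa=\frac23(2\sigma-b)(3\sigma+b-1)$ and
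\[
4\theta=\frac{(6\sigma-b-2)(\sigma+1-b)}{(2\sigma-b)(3\sigma+b-1)},\qquad
1-4\theta=\frac{2(b-1)(3\sigma-b-1)}{(2\sigma-b)(3\sigma+b-1)}.
\]
By \eqref{params}, none of $k$, $\kappa$, $a-b$, $b-1$, $\theta$, $1-4\theta$ is zero. At the classical values, $\kappa=9880/27$ and $\theta=415/1976$.

We need psi series that depend holomorphically on $\ep$ and on the free constants, so we develop them afresh.

\subsection{Formal development}

Let $s$ be the location of the singularity, $\tau=t-s$ and $\eta=\log\tau$. We seek solutions
\begin{equation}
q=\frac{1+f}{\tau},\qquad w=\frac{g}{\tau^2},\qquad
f=\sum_{n\ge1}f_n(\eta)\tau^n,\qquad g=\sum_{n\ge1}g_n(\eta)\tau^n,
\label{psi}
\end{equation}
where $f_n$ and $g_n$ are polynomials. Let $W(\eta)$ and $E(\eta)$ be the coefficients of $\tau^0$ in $w$ and $H$.

\begin{lem}
There is a constant $\mu$, depending only on $a,b,k,c$, such that every formal solution \eqref{psi} of \eqref{sys} satisfies
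\begin{equation}
W=U+\ep^2\kappa\eta,\qquad E=V+\theta W^2+\ep^2\mu W
\label{UV}
\end{equation}
for some constants $U$ and $V$. Each $(U,V)\in\C^2$ occurs for exactly one formal solution. Its coefficients $f_n$, $g_n$ are polynomials in $\eta,\ep,U,V$ of degree at most $n$ in $\eta$.
\label{formal}
\end{lem}

\begin{proof}
The operator $\delta=\tau\,d/d\tau$ acts on the coefficient of $\tau^n$ as $n+\partial$, where $\partial=d/d\eta$. The system becomes
\begin{equation}
\begin{aligned}
(\delta-2)g&=\ep\tau\bigl(k(1+f)^2-bg\bigr)+\ep^3c\tau^3,\\
(\delta+1)(\delta-4)f&=g+gf+6f^2+2f^3-\ep a\tau(\delta-1)(1+f).
\end{aligned}
\label{rec}
\end{equation}
For $j\ne0$, the operator $j+\partial$ is invertible on polynomials and preserves degree. Hence \eqref{rec} determines $g_1,f_1,g_2,f_2,\ldots$ in turn, except for one additive constant in $g_2=W$ and one in $f_4$. The first steps give $g_1=-\ep k$, $f_1=\ep(k-a)/6$, $\partial W=\ep^2\kappa$, and $f_2=-W/6+\mathrm{const}\cdot\ep^2$. Write $\equiv$ for equality up to $\ep^3$ times a constant depending only on $a,b,k,c$. Then
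\[
g_3\equiv-\ep(b+k/3)W,\qquad f_3\equiv\ep(3b+k-a)W/12.
\]
The coefficient of $\tau^{-1}$ in $q^2$ is $2f_1$. In $q'^2$, $q^4$ and $wq^2$ it is, respectively,
\begin{align*}
-2(2+\partial)f_3&\equiv-\ep(3b+k-a)W/3,\\
4f_3+12f_1f_2+4f_1^3&\equiv\ep bW,\\
g_3+2g_2f_1+g_1(2f_2+f_1^2)&\equiv\ep\bigl((k-a)/3-b\bigr)W.
\end{align*}
The coefficient of $\tau^{-1}$ in \eqref{energy} therefore reads $\partial E=\ep^2(a-b)\ell W+\ep^4\nu$ for a constant $\nu$. This gives \eqref{UV} with $\mu=\nu/\kappa$.

Adding a constant to $f_4$ changes $E$ by $-10$ times that constant, so $U$ and $V$ can serve as the two free constants. The degree in $\eta$ is $0$ for $n=1$, at most $1$ for $n=2,3$, and at most $3$ for $n=4$. The bound for larger $n$ follows from \eqref{rec} by induction.
\end{proof}

At the classical parameters, the series in Table 1 of \cite{VS} has the form \eqref{psi} with $\ep=1$. In the variables $q,w$ its coefficients are real polynomials in $\eta+C$ and $D$, and $D$ first enters as the term $D/2$ of $f_4$. It follows that
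\begin{equation}
t_0=s,\qquad U=\kappa C+\text{a constant},\qquad V=-5D+\text{a real constant}.
\label{CD}
\end{equation}

\subsection{Convergence}

The next lemma adapts the majorant argument of \cite[Section 4]{VS}.

\begin{lem}
For $(\ep,U,V)$ in a compact set, there is a constant $K$ such that $\abs{f_n(\eta)}+\abs{g_n(\eta)}\le K^n(2+\abs\eta)^n$ for all $n$ and $\eta$.
\end{lem}

\begin{proof}
The norm $\norm{\sum c_j\eta^j}=\sum2^j\abs{c_j}$ is submultiplicative, and $\norm\partial\le n/2$ on polynomials of degree at most $n$. On that space, for $n\ge10$, the inverses of $n-2+\partial$ and $n-4+\partial$ have norm at most $1$, and the inverse of $n+1+\partial$ has norm at most $2/n$. The last bound compensates for the factor $\delta-1$ in \eqref{rec}.

Put $B_n=\norm{f_n}+\norm{g_n}$ and $B=\sum B_n\tau^n$. For $n\geq10$, \eqref{rec} bounds $B_n$ by a constant times the coefficient of $\tau^n$ in $\tau B+\tau B^2+B^2+B^3$. So, for large $K_1$, the series $B$ is majorized by the solution of
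\[
Y=K_1(\tau+\cdots+\tau^9+\tau Y+\tau Y^2+Y^2+Y^3),\qquad Y(0)=0.
\]
By the implicit function theorem $Y$ is analytic at $0$, and hence $B_n\le K^n$.
\end{proof}

The series \eqref{psi} thus converge locally uniformly where $K\abs{e^\eta}(2+\abs\eta)<1$. They can be multiplied and differentiated term by term, so they solve \eqref{sys}. We write $\Psi_\ep(\eta;U,V)$ for the resulting triple $(q,q',w)$, which is holomorphic in all four arguments. We call $\Psi_\ep(\log(t-s);U,V)$ the {\it singular solution with data $(s,U,V)$}. Any finite number of turns around $s$ can be made on a small enough circle, so all its branches near $s$ are continuations of one another within an arbitrarily small punctured disc.

Uniqueness in Lemma \ref{formal} gives two rules. One turn around $s$ has the effect
\begin{equation}
\Psi_\ep(\eta+2\pi i;U,V)=\Psi_\ep(\eta;U+2\pi i\kappa\ep^2,V).
\label{turn}
\end{equation}
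Rescaling about $s$ has the effect
\begin{equation}
\Psi_1(\eta;U,V)\longmapsto\Psi_\ep\bigl(\eta-\log\ep;\ \ep^2(U+\kappa\log\ep),\ \ep^4V\bigr).
\label{scale}
\end{equation}

\begin{lem}
Fix $(\ep_0,U_0,V_0)$ and let $\rho>0$ be small enough. For $\ep$ near $\ep_0$, every point of $\C^3$ near $\Psi_{\ep_0}(\log\rho;U_0,V_0)$ equals $\Psi_\ep(\log(\rho-s);U,V)$ for a unique $(s,U,V)$ near $(0,U_0,V_0)$. These data depend holomorphically on the point and on $\ep$. The corresponding series converges for $0<\abs\tau\le2\rho$, $\abs{\Im\eta}\le2\pi$.
\label{chart}
\end{lem}

\begin{proof}
Multiply the three components of $\Psi_{\ep_0}(\log(\rho-s);U,V)$ by $\rho$, $\rho^2$, $\rho^2$. As $\rho\to0$, the derivatives with respect to $s$, $U$, $V$ at $(0,U_0,V_0)$ are
\[
\rho^{-1}\bigl((1,-2,0)+o(1)\bigr),\qquad
\rho^2\bigl((-\tfrac16,-\tfrac16,1)+o(1)\bigr),\qquad
\rho^4\bigl((-\tfrac1{10},-\tfrac3{10},0)+o(1)\bigr).
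\]
They are linearly independent for small $\rho$, and the implicit function theorem applies.
\end{proof}

\section{Proof of density}

\subsection{From one singularity to the next}

For $\ep=0$, both $w$ and $H$ are constant. The series $\Psi_0(\cdot\,;U,V)$ is then the Laurent series of the solution of
\[
q'^2=q^4+Uq^2+H,\qquad H=V+\theta U^2,
\]
with a pole of residue $1$ at $0$. Because $\theta(1-4\theta)\ne0$, the quartic has distinct roots for $(U,V)$ near $(1,0)$. In that case $q$ is an elliptic function, and $q^2+U/3$ is the Weierstrass function with invariants
\[
\gamma_2=4(U^2/3-H),\qquad\gamma_3=4(UH/3-2U^3/27).
\]
Let $q_*$ be the solution for $(U,V)=(1,0)$ and $\Lambda$ the lattice of its poles. Each $\omega\in\Lambda$ extends to a holomorphic period $\omega(U,V)$ of $q^2$. Let $\omega_1,\omega_2$ be a basis of $\Lambda$. We use three facts.

\begin{enumerate}
\item[(E1)] We have $q_*(\tau+\omega)=\chi(\omega)q_*(\tau)$ for a homomorphism $\chi:\Lambda\to\{\pm1\}$. It is onto, since no elliptic function has just one simple pole in a period cell.
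\item[(E2)] The integral $J(\omega)=\int_\tau^{\tau+\omega}q_*^2$ is independent of $\tau$ and of the path, and is additive in $\omega$. Legendre's relation gives $\omega_1J(\omega_2)-\omega_2J(\omega_1)=\pm2\pi i$.
\item[(E3)] The map $(U,V)\mapsto(\omega_1(U,V),\omega_2(U,V))$ has nonzero Jacobian at $(1,0)$. Indeed, $\gamma_2$ and $\gamma_3$ are holomorphic functions of the periods, and $\partial(\gamma_2,\gamma_3)/\partial(U,V)=16H/3\neq0$.
\end{enumerate}

\begin{lem}
Let $\omega\in\Lambda$. There are functions $\hat\omega,\hat U,\hat V$ of $(\ep,U,V)$, holomorphic near $(0,1,0)$, with the following properties. The singular solution of \eqref{sys} with data $(0,U,V)$ continues, within a fixed bounded set, to the singular solution with data $(\hat\omega,\hat U,\hat V)$ if $\chi(\omega)=1$, and to its mirror image if $\chi(\omega)=-1$. At $\ep=0$ we have $\hat\omega=\omega(U,V)$. Moreover
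\[
(\ep\hat\omega,\ \hat U-U,\ \hat V-V)=\ep X(U,V)+O(\ep^2),
\]
where $X$ is holomorphic, $X(U,0)=(\omega U^{-1/2},\ \alpha U^{1/2},\ \beta U^{3/2})$, and
\begin{equation}
\alpha=kJ(\omega)-b\omega,\qquad
\beta=\frac{4(b-1)\theta}{3}\Bigl(\omega+\frac{2k}{a-b}J(\omega)\Bigr).
\label{ab}
\end{equation}
\label{passage}
\end{lem}

\begin{proof}
Take $\rho$ as in Lemma \ref{chart} for $(0,1,0)$, and fix a path from $\rho$ to $\omega+\rho$ that avoids $\Lambda$. For $(\ep,U,V)$ near $(0,1,0)$, the solution with value $\Psi_\ep(\log\rho;U,V)$ at $\rho$ continues along this path. Up to mirror image, it arrives near $\Psi_0(\log\rho;1,0)$. Lemma \ref{chart} then defines $\hat\omega,\hat U,\hat V$. At $\ep=0$ they are $\omega(U,V),U,V$.

For the first order terms, move the end of the path to $\omega(U,V)+\rho$. On a singular solution, for $\tau$ near $\rho$,
\[
(w,H)=(U,\ V+\theta U^2)+\ep A(\tau,U,V)+O(\ep^2)
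\]
with $A$ holomorphic. The arguments of $A$ at the two ends of the path differ by $O(\ep)$. Hence, up to $O(\ep^2)$, the increments of $U$ and $V+\theta U^2$ equal the increments of $w$ and $H$ along the path.

These are found by integrating \eqref{sys} and \eqref{energy} along the solution with $\ep=0$. For the moment, let $\omega$ and $J=\int q^2$ refer to the parameters $(U,V)$. Since $qq'$ has period $\omega$, we have $\int(q'^2+2q^4+Uq^2)=0$. Together with $q'^2=q^4+Uq^2+H$, this gives
\[
\int q^4=-\frac{2UJ+H\omega}{3},\qquad\int q'^2=\frac{UJ+2H\omega}{3}.
\]
To first order, the increments of $w$ and $H$ are therefore
\[
\ep(kJ-bU\omega)\qquad\text{and}\qquad\ep\Bigl(\ell UJ+\frac{k-4a}{3}H\omega\Bigr).
\]
The increment of $V$ is the second of these minus $2\theta U$ times the first.

When $V=0$, the solution is $U^{1/2}q_*(U^{1/2}\tau)$. So $H=\theta U^2$, while $\omega$ and $J$ are their values at $U=1$ multiplied by $U^{-1/2}$ and $U^{1/2}$. This gives the stated form of $X(U,0)$, with $\alpha$ as claimed and
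\[
\beta=(\ell-2\theta k)J(\omega)+\theta(6b+k-4a)\omega/3.
\]
Finally, $6b+k-4a=4(b-1)$, and $\ell=2\kappa\theta/(a-b)$ gives $\ell-2\theta k=2\theta k(6b+k-4a)/(3(a-b))$.
\end{proof}

\subsection{Density of the singular data}

Let $S$ be a connected Riemann surface with a local biholomorphism to the $t$-plane. We use $t$ as a local coordinate on $S$, so that solutions can be continued along paths in $S$. Each point $(s,U,V)$ of $S\times\C^2$ defines a singular solution of the Lorenz system ($\ep=1$) near $s$. Call two points {\it equivalent} if their singular solutions are continuations of one another along a path in $S$.

\begin{thm}
Every equivalence class is dense in $S\times\C^2$. For $S=\C$, a measurable union of classes is either null or has null complement.
\label{local}
\end{thm}

\begin{proof}
The coefficient of $J(\omega)$ is nonzero in both formulas of \eqref{ab}. By (E2), neither $\alpha$ nor $\beta$ vanishes identically on $\Lambda$. A group is not the union of two proper subgroups, so some $\omega\neq0$ has $\alpha\beta\ne0$. After doubling it we also have $\chi(\omega)=1$.

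\medskip\noindent{\it Commutators.} Put $h=2\pi i\kappa\ep^2$. For small $\ep$ and $(U,V)$ near $(1,0)$, define
\[
M(s,U,V)=(s,U+h,V),\qquad T_0(s,U,V)=(s+\ep\hat\omega,\hat U,\hat V),\qquad T_{j+1}=M^{-1}T_jMT_j^{-1}.
\]
We claim that, for $j=0,1,2$ and $(U,V)$ in a fixed neighborhood of $(1,0)$,
\begin{equation}
T_j=\id+\ep h^jY_j,\qquad Y_j=\partial_U^jX+O(\ep),
\label{comm}
\end{equation}
with $Y_j$ holomorphic in $(\ep,U,V)$. For $j=0$ this is Lemma \ref{passage}. If it holds for $j$, then $P'=T_j^{-1}P$ is $P+O(\ep)$, and
\[
T_{j+1}P=P'+\ep h^jY_j(MP')=P+\ep h^j\bigl(Y_j(MP')-Y_j(P')\bigr).
\]
This gives the claim for $j+1$.

\medskip\noindent{\it Return to the original scale.} Let $N$ be an integer of large modulus and let $\ep$ be either root of $\ep^2=1/(2\pi i\kappa N)$. By \eqref{turn} and \eqref{scale}, $N$ turns around $s$ followed by rescaling change $(U,V)$ according to the map
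\begin{equation}
L(s,U,V)=\bigl(s,\ 1+\ep^2(U+\kappa\log\ep),\ \ep^4V\bigr),
\label{L}
\end{equation}
where $\log\ep$ is the principal value. As $\abs N\to\infty$, $L(s,U,V)$ tends to $(s,1,0)$ uniformly on compact sets. So the maps $G_j=L^{-1}T_jL$ are defined on any given compact subset of $S\times\C^2$ once $\abs N$ is large.

The map $L^{-1}ML$ adds $2\pi i\kappa$ to $U$, and so it takes each point to an equivalent point. The same is true of $L^{-1}T_0L$. It amounts to making $N$ turns, passing to the next singularity as in Lemma \ref{passage}, and making $-N$ turns there, all within distance $O(\ep)$ of $s$. Each $G_j$ is a word of fixed length in these two maps and their inverses. Hence $G_j$ takes each point to an equivalent point.

The map $L^{-1}$ multiplies displacements in $s$, $U$, $V$ by $1$, $\ep^{-2}$, $\ep^{-4}$. From \eqref{comm} and the formula for $X(U,0)$ we obtain, uniformly on compact sets,
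\begin{equation}
\begin{aligned}
G_2(s,U,V)&=\bigl(s+o(\ep),\ U+o(\ep),\ V+\ep\lambda_2+o(\ep)\bigr),\\
G_1(s,U,V)&=\bigl(s+o(\ep),\ U+\ep\lambda_1+o(\ep),\ *\,\bigr),\\
G_0(s,U,V)&=\bigl(s+\ep\lambda_0+o(\ep),\ *\,,\ *\,\bigr).
\end{aligned}
\label{G}
\end{equation}
Here $\lambda_0=\omega$, $\lambda_1=\pi i\kappa\alpha$ and $\lambda_2=\frac34(2\pi i\kappa)^2\beta$ are all nonzero. The entries marked $*$ may be large. Since both signs of $N$ and both square roots are allowed, $\ep$ can tend to $0$ along each of four rays at right angles to one another.

\medskip\noindent{\it Passage to the limit.} Suppose that maps $\phi_m$ satisfy $\phi_m=\id+d_m(v+o(1))$ locally uniformly on an open set of $\C^d$, where $v$ is a fixed vector and $d_m\downarrow0$. Summing the increments shows that, for $p>0$, the $\lfloor p/d_m\rfloor$-th iterate of $\phi_m$ converges to the translation by $pv$. The convergence is locally uniform on the set of $P$ for which the segment $[P,P+pv]$ lies in the open set.

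Let $F$ be the closure of a class. By continuity, the $G_j$ map $F$ into itself wherever they are defined. We apply the observation above to $G_2$, over a coordinate disc of $S$ and along each of the four rays. It shows that $F$ is invariant under all translations of $V$. So $F=F_1\times\C$ with $F_1\subset S\times\C$ closed.

The first two components of $G_1(s,U,0)$ now define maps of $F_1$ into itself. The same argument gives $F_1=F_2\times\C$ with $F_2\subset S$ closed. Finally, the first component of $G_0(s,0,0)$ maps $F_2$ into itself. Hence $F_2$ is locally invariant under short translations in four perpendicular directions, and so it is open. As $S$ is connected, $F_2=S$.

\medskip\noindent{\it Measurable sets.} Let $\varphi$ be the indicator function of a measurable union of classes in $\C^3$. The iterates used above are holomorphic, so they converge in $C^1$ on compact sets. Approximation of $\varphi$ by continuous functions shows that its compositions with these iterates converge to its translate in $L^1_{\rm loc}$. Using $G_2$, we get $\varphi=\varphi_1(s,U)$ almost everywhere.

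There are countably many maps $G_1$, and each is a local biholomorphism. By Fubini's theorem there is a $V_0$ such that, for all large $\abs N$, the first two components of $G_1(s,U,V_0)$ preserve $\varphi_1$ almost everywhere on their domain. These maps are close to the identity on compact sets, so they preserve null sets and can be iterated. We get $\varphi=\varphi_2(s)$ almost everywhere. The same argument with $G_0(s,U_0,V_0)$, for a suitable pair $(U_0,V_0)$, shows that $\varphi_2$ is almost everywhere constant.
\end{proof}

\subsection{Finding and separating singularities}

To use Theorem \ref{local} we need a singularity to start from. We also need it to belong to only one of the given solutions.

\begin{lem}
An entire solution of the Lorenz system of finite order is trivial.
\label{entire}
\end{lem}

\begin{proof}
If $q\equiv0$, the solution lies on the $z$-axis. Otherwise consider the entire function
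\[
R=w+2q^2=\frac{q''+aq'}{q}.
\]
By Nevanlinna's lemma on the logarithmic derivative \cite{Hayman}, the means of $\log^+\abs{q'/q}$ and $\log^+\abs{q''/q}$ over $\abs t=\rho$ are $O(\log\rho)$. Hence $R$ is a polynomial. The equation for $w$ gives
\[
4q(q'+\sigma q)=R'+bR-c=:Q.
\]
If $Q\equiv0$, then $q$ is a multiple of $e^{-\sigma t}$. This gives $R=-\sigma$ and $Q=-b\sigma r\ne0$, a contradiction. So $Q$ is a nonzero polynomial, and $q$ has finitely many zeros.

Solving the linear equation for $q^2$, we get $q^2=Q_1+Ae^{-2\sigma t}$ with $Q_1$ a nonzero polynomial. By Hadamard's factorization theorem, this has infinitely many zeros unless $A=0$. Thus $q$ is a polynomial. Then $R\to0$ at infinity, so $R=0$ and $Q$ is constant. Since $q$ divides $Q$, both $q$ and $w=-2q^2$ are constant.
\end{proof}

\begin{defn}
Let $u_1,\ldots,u_n$ be solutions of \eqref{sys} near a common point. A {\it joint singularity} is a path from that point to a point $s$, ending in a straight segment, with the following property. Every $u_j$ continues along the path short of its endpoint, and is then either holomorphic at $s$ or, up to mirror image, a singular solution centered at $s$. The set $I$ of indices of the second kind must be nonempty. We call it the {\it index set}.
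\end{defn}

\begin{lem}
Let $v_1,\ldots,v_n$ be solutions of \eqref{sys} with $\ep=0$ that are meromorphic on $\C$ and finite at $\tau_1$. Let $\omega$ be a pole of $v_j$ exactly for $j\in I_0\neq\emptyset$. Fix a small $\rho>0$ and a path from $\tau_1$ to $\omega+\rho$ that avoids all poles. Suppose that $\ep$ is small and that $u_1,\ldots,u_n$ solve \eqref{sys} with $u_j(\tau_1)$ close to $v_j(\tau_1)$.

Then each $u_j$ with $j\in I_0$ continues along the path to a singular solution, or the mirror image of one, centered at a point $s_j$ near $\omega$. For some $j\in I_0$, the tuple has a joint singularity with index set $\{i\in I_0:s_i=s_j\}$.
\label{persist}
\end{lem}

\begin{proof}
At a pole of $v_j$, the component $q$ has a simple pole with residue $\pm1$. By uniqueness in Lemma \ref{formal}, the Laurent series is some $\Psi_0$ or its mirror image. Continuous dependence and Lemma \ref{chart} give the first assertion. For $j\notin I_0$, continuous dependence shows that $u_j$ is holomorphic on $\abs{\tau-\omega}\le2\rho$.

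Choose an $s_j$ nearest to $\omega+\rho$, and go to it from $\omega+\rho$ along a straight segment. If $s_i\ne s_j$, the closed segment misses $s_i$. On the segment $\abs{\tau-s_i}\le2\rho$, and $\arg(\tau-s_i)$ varies by less than $\pi$. So the series for $u_i$ converges along the whole segment, and $u_i$ is holomorphic at $s_j$.
\end{proof}

\begin{lem}
Every admissible tuple of solutions of the Lorenz system has a joint singularity whose index set is a single index $j$. It can be chosen so that $u_j$ is a singular solution there, and not the mirror image of one.
\label{separate}
\end{lem}

\begin{proof}
{\it Existence.} Consider the largest open disc about the initial point on which all the $u_j$ are holomorphic. We claim that the ratio
\[
\frac{\max_j\bigl(\abs{q_j}^2+\abs{q_j'}\bigr)}{1+\max_j\abs{w_j}}
\]
is unbounded there. If it were bounded, we would have $\abs{w_i'}\le K(1+\max_j\abs{w_j})$ for all $i$. By Gronwall's inequality along radii, all components would be $O(e^{K\abs t})$. Bounded solutions on a finite disc extend to a larger disc by Cauchy's existence theorem. So the solutions would be entire of finite order, contrary to Lemma \ref{entire}.

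Take points $t_m$ at which the ratio tends to infinity, and let $\ep_m^{-2}$ be the numerator at $t_m$. Rescale about $t_m$ with $\ep=\ep_m\to0$. Along a subsequence, the rescaled initial values converge to those of solutions $v_j$ of \eqref{sys} with $\ep=0$ and $w=0$, not all of them zero. A nonzero solution of $q''=2q^3$ is either elliptic or of the form $\pm1/(\tau-\tau_0)$. In both cases it is meromorphic on $\C$ and has a pole. Lemma \ref{persist} and \eqref{scale} give a joint singularity.

\medskip\noindent{\it Separation.} Take a joint singularity at $s$ whose index set $I$ is as small as possible. Let $(s,U_j,V_j)$, $j\in I$, be the data with respect to a common branch of $\eta$. By admissibility, the pairs $(U_j,V_j)$ are distinct.

Make $N$ turns around $s$ on a small circle, rescale with $\ep^2=1/(2\pi i\kappa N)$, and move out along the positive real axis of the new variable to $\tau_1=\rho$. For $j\in I$, the new constants $(\tilde U_j,\tilde V_j)$ are given by \eqref{L}. They are distinct and tend to $(1,0)$ as $N\to\infty$. For $j\notin I$, the rescaled solution tends to $0$. So for any fixed $\omega\in\Lambda$ and large $N$, Lemma \ref{persist} applies with $I_0=I$ and the path of Lemma \ref{passage}. The new centers are $s_j=\hat\omega(\ep,\tilde U_j,\tilde V_j)$.

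By (E3) and the inverse function theorem, $(U,V)\mapsto(\hat\omega_1,\hat\omega_2)$ is injective on a fixed neighborhood of $(1,0)$ for all small $\ep$. If $I$ contained two indices, their new centers would therefore differ for $\omega=\omega_1$ or for $\omega=\omega_2$. Lemma \ref{persist} would then give a smaller index set. Hence $I=\{j\}$.

If $u_j$ is the mirror image of a singular solution, we repeat the construction with an $\omega$ for which $\chi(\omega)=-1$. Such an $\omega$ exists by (E1).
\end{proof}

\subsection{Density of complete graphs}

\begin{proof}[Proof of Theorem \ref{main}]
Identify a point of $\C\times\C^{3n}$ with the tuple of solutions that it determines as an initial condition. The complete graphs are the leaves of a nonsingular holomorphic foliation, and $t$ is a local coordinate on each leaf. The admissible points form a union of leaves $\mathcal A$. As the complement of a proper algebraic subset, $\mathcal A$ is open, connected and dense.

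We use induction on $n$. For $n=0$ the only leaf is $\C$. Let $n\ge1$, and let $\mathcal A_j$ be the set of points of $\mathcal A$ that have a joint singularity as in Lemma \ref{separate} with index $j$. The sets $\mathcal A_j$ cover $\mathcal A$. We claim that each $\mathcal A_j$ is open, and that the leaf through any point of $\mathcal A_j$ has all of $\mathcal A_j$ in its closure. It is enough to treat $j=n$.

Let $P\in\mathcal A_n$, with a joint singularity at $s$. After a change of the path close to $s$, all $n$ solutions continue to a point $s+\rho$ at which Lemma \ref{chart} applies to $u_n$, and $u_1,\ldots,u_{n-1}$ are holomorphic on $\abs{t-s}\le2\rho$. For an initial condition $P'$ near $P$, with initial time $t'$, the same continuation gives data $(s',U',V')$ for the last solution. Put
\[
\Theta(P')=\bigl(t';\ s',u_1(s'),\ldots,u_{n-1}(s');\ U',V'\bigr),
\]
where the $u_i$ now belong to $P'$. Every step in the definition of $\Theta$ is holomorphic and can be reversed. So $\Theta$ is a biholomorphism between neighborhoods of $P$ and $\Theta(P)$. In particular, $\mathcal A_n$ is open.

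Now let $Q\in\mathcal A_n$, and let $S$ be the leaf of its first $n-1$ solutions. By induction, $S$ is dense in $\C\times\C^{3(n-1)}$. The path to the joint singularity of $Q$ lifts to $S$, endpoint included. So the last solution of $Q$ determines an equivalence class in $S\times\C^2$, which is dense there by Theorem \ref{local}. The class is therefore dense in $\C\times\C^{3(n-1)}\times\C^2$. Write $\Theta(P)=(t;\xi)$ and choose points $\xi_m\to\xi$ in the class. The points $\Theta^{-1}(t;\xi_m)$ lie on the leaf through $Q$ and tend to $P$. This proves the claim.

Finally, let $F$ be the closure in $\mathcal A$ of a leaf. It is a union of leaves. Each $P\in F$ belongs to some $\mathcal A_j$, and by the claim $F$ contains this neighborhood of $P$. So $F$ is both open and closed in $\mathcal A$, and $F=\mathcal A$.
\end{proof}

\section{Dense branching and the Lorenz transcendents}

We begin with the constants of the psi series.

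\begin{proof}[Proof of Theorem \ref{data}]
By Lemma \ref{separate} with $n=1$, the solution $u$ continues to a singular solution. By Theorem \ref{local} with $S=\C$, the data $(s,U,V)$ of its continuations are dense in $\C^3$. Now use \eqref{CD}.
\end{proof}

The paths in that proof are complicated, and one might hope that $D$ is real at least when the singularity is reached directly from the real axis. That is not so either.

\begin{thm}
At the classical parameters, some real solution has a psi series singularity that is reached from the real axis along a vertical segment and at which $D$ is not real.
\label{notreal}
\end{thm}

\begin{proof}
Since $3/16<\theta<1/4$, we have $q_*'^2=(q_*^2+e_1)(q_*^2+e_2)$ with $1/4<e_1<e_2$, and $\Lambda$ is rectangular. Let $\omega$ be its imaginary generator. On the vertical line through the real half period, $q_*^2=-e_1\sin^2\phi$, and $d\tau$ is proportional to $(e_2-e_1\sin^2\phi)^{-1/2}d\phi$. This weight increases with $\sin^2\phi$, so $J(\omega)/\omega<-e_1/2<-1/8$. As $2k/(a-b)=208/25>8$, formula \eqref{ab} gives $\beta\ne0$.

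On the horizontal line through $\omega/2$, $q_*$ is purely imaginary. For small $\ep>0$, take the solution of \eqref{sys} with the value $(q_*,q_*',1)$ at $\omega/2$. If this line is taken as the real axis and the rescaling is undone, it becomes a real solution of \eqref{lorenz}. By continuous dependence and Lemma \ref{chart}, it has psi series singularities near $0$ and near $\omega$, each reached from the line along a vertical segment.

The two singularities are reflections of one another, and $\theta$ and $\mu$ are real. So their constants $V$ and $\hat V$ are complex conjugates. By Lemma \ref{passage}, $\hat V-V=\ep(\beta+o(1))\ne0$. Hence $V$ is not real, and by \eqref{scale} and \eqref{CD} neither is $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodic}]
Let $B$ be the set in question, and let $\hat B\subset\C^3$ be the set of data whose singular solutions have their graphs in $B$. Then $\hat B$ is a union of equivalence classes. Near every nontrivial initial condition, the map $\Theta$ of Section 4.4, with $n=1$, is a biholomorphism that takes $B$ to $\C\times\hat B$. Every triple of data occurs in the image of such a map. So $\hat B$ is measurable, and by Theorem \ref{local} either it or its complement is null. The trivial initial conditions form a null set, so the same alternative holds for $B$.
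\end{proof}

\begin{proof}[Proof of Theorem \ref{algebra}]
(i) After clearing denominators, an algebraic relation over $\mathcal M$ is a nonzero entire function on $\C\times\C^{3n}$ that vanishes along the tuple. By analytic continuation it vanishes on the complete graph. This contradicts Theorem \ref{main}.

(ii) Suppose that the transcendence degree is $1$ or $2$. Let $K'\subset K$ be a countable subfield, closed under differentiation, that contains $\sigma,r,b$ and the coefficients of a nonzero polynomial vanishing at $u$. Let $P_1\ne0,P_2,\ldots,P_l$ generate the ideal of polynomials in $K'[x,y,z]$ that vanish at $u$. This ideal is closed under differentiation along \eqref{lorenz}. So for any solution $v$, the functions $P_i(t,v(t))$ satisfy a homogeneous linear differential system whose coefficients are polynomials in $v$ over $K'$.

Choose $t_1$ that is neither a zero nor a pole of any nonzero element of the countable field $K'(u)$. Evaluation at $t_1$ embeds $K'(u)$ in $\C$. Let $K''$ be the image of $K'$. Some coordinate of $u(t_1)$ is transcendental over $K''$, so $u(t_1)$ has infinitely many images under the automorphisms of $\C$ that fix $K''$. Each image is a common zero of the $P_i(t_1,\cdot)$. None lies on the $z$-axis or is an equilibrium, because those conditions are defined over $K''$. By the linear system, the solutions $v$ with these initial values satisfy $P_1(t,v(t))\equiv0$.

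Let $p_1,\ldots,p_n$ be the monomials that occur in $P_1$, and choose an admissible tuple $v_1,\ldots,v_n$ among these solutions. Then $\det(p_i(v_j))\equiv0$. Distinct monomials are linearly independent, so this determinant is a nonzero polynomial in the $3n$ components. This contradicts (i).

(iii) Suppose that a nontrivial $u$ is algebraic over $K_i$, with $i$ as small as possible. By (i), $i\ge1$. By (ii), $u$ has transcendence degree $3$ over $K_{i-1}$. So $K_i$ is generated by a fundamental matrix, and is a Picard--Vessiot extension of $K_{i-1}$. We use the standard fact that an element of such an extension fixed by all differential automorphisms over $K_{i-1}$ lies in $K_{i-1}$ \cite[Chapter 1]{vdPS}.

The field $K_i$ has finite transcendence degree over $\mathcal M$, and each finite extension of $K_i$ can be realized by meromorphic functions on a smaller disc. By (i), the algebraic closure of $K_i$ therefore contains only finitely many nontrivial solutions. Every extension to the algebraic closure of a differential automorphism of $K_i$ over $K_{i-1}$ commutes with differentiation, and so permutes these solutions. The elementary symmetric functions of their $x$-components thus lie in $K_{i-1}$, and likewise for $y$ and $z$. Hence $u$ is algebraic over $K_{i-1}$, a contradiction.
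\end{proof}

\section{Conclusion}

The logarithm in the psi series of the Lorenz system first appears in the third term, and close to the singularity it is a small correction. Globally it is decisive. It makes the graph of every nontrivial solution dense, and it leaves no algebraic relation among such solutions other than the symmetry of the equations. The proofs use only the first few coefficients of the series, Legendre's relation, and standard function theory.

Two matters are left open. We do not know the exact set of parameters for which Theorem \ref{main} fails, and parts of the planes excluded by \eqref{params} may be excluded only by the method. Also, the solutions in Theorem \ref{notreal} are large and lie far from the attractor. For orbits on the attractor, the constants at the singularities nearest the real axis may still carry information about the real dynamics. Theorem \ref{data} shows that a search for such information must distinguish those singularities from the ones on other sheets.

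\begin{thebibliography}{99}

\bibitem{CK} R.~D. Costin and M.~D. Kruskal, {\it Nonintegrability criteria for a class of differential equations with two regular singular points}, Nonlinearity, 16 (2003).

\bibitem{FS} J.~E. Forn\ae ss and N. Sibony, {\it Riemann surface laminations with singularities}, arXiv:0803.0703.

\bibitem{FLT} J.-D. Fournier, G. Levine, and M. Tabor, {\it Singularity clustering in the Duffing oscillator}, J. Phys. A, 21 (1988), pp.~33--54.

\bibitem{FJM} J. Freitag, R. Jaoui, and R. Moosa, {\it When any three solutions are independent}, Invent. Math., 230 (2022), pp.~1249--1265.

\bibitem{Ghys} \'E. Ghys, {\it Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e}, Bol. Soc. Brasil. Mat., 24 (1993), pp.~137--178.

\bibitem{Hayman} W.~K. Hayman, {\it Meromorphic Functions}, Clarendon Press, Oxford, 1964.

\bibitem{HSL} K. Huang, S. Shi, and W. Li, {\it Meromorphic and formal first integrals for the Lorenz system}, J. Nonlinear Math. Phys., 25 (2018), pp.~106--121.

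\bibitem{IY} Yu. Ilyashenko and S. Yakovenko, {\it Lectures on Analytic Differential Equations}, AMS, Providence, 2008.

\bibitem{Jaoui} R. Jaoui, {\it On the density of strongly minimal algebraic vector fields}, arXiv:2301.06362.

\bibitem{KC} M.~D. Kruskal and P.~A. Clarkson, {\it The Painlev\'e--Kowalevski and poly-Painlev\'e tests for integrability}, Stud. Appl. Math., 86 (1992), pp.~87--165.

\bibitem{LT} G. Levine and M. Tabor, {\it Integrating the nonintegrable: analytic structure of the Lorenz system revisited}, Phys. D, 33 (1988), pp.~189--210.

\bibitem{LZ} J. Llibre and X. Zhang, {\it Invariant algebraic surfaces of the Lorenz system}, J. Math. Phys., 43 (2002), pp.~1622--1645.

\bibitem{LR} F. Loray and J.~C. Rebelo, {\it Minimal, rigid foliations by curves on $\mathbb{CP}^n$}, J. Eur. Math. Soc., 5 (2003), pp.~147--201.

\bibitem{Lorenz} E.~N. Lorenz, {\it Deterministic nonperiodic flow}, J. Atmos. Sci., 20 (1963), pp.~130--141.

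\bibitem{MZ} S. Melkonian and A. Zypchen, {\it Convergence of psi-series solutions of the Duffing equation and the Lorenz system}, Nonlinearity, 8 (1995), pp.~1143--1157.

\bibitem{Nakai} I. Nakai, {\it Separatrices for non solvable dynamics on $\C,0$}, Ann. Inst. Fourier, 44 (1994), pp.~569--599.

\bibitem{Nishioka} K. Nishioka, {\it Algebraic independence of Painlev\'e first transcendents}, Funkcial. Ekvac., 47 (2004), pp.~351--360.

\bibitem{vdPS} M. van der Put and M.~F. Singer, {\it Galois Theory of Linear Differential Equations}, Springer, Berlin, 2003.

\bibitem{Robbins} K.~A. Robbins, {\it Periodic solutions and bifurcation structure at high $R$ in the Lorenz model}, SIAM J. Appl. Math., 36 (1979), pp.~457--472.

\bibitem{SD} P. Swinnerton-Dyer, {\it The invariant algebraic surfaces of the Lorenz system}, Math. Proc. Cambridge Philos. Soc., 132 (2002), pp.~385--393.

\bibitem{TW} M. Tabor and J. Weiss, {\it Analytic structure of the Lorenz system}, Phys. Rev. A, 24 (1981), pp.~2157--2167.

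\bibitem{VS} D. Viswanath and S. \c{S}ahuto\u{g}lu, {\it Complex singularities and the Lorenz attractor}, SIAM Rev., 52 (2010), pp.~294--314; numbering as in arXiv:0901.4968.

\end{thebibliography}

\end{document}
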